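\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\sr}{\mathsf r}
\newcommand{\sJ}{\mathsf J}
\newcommand{\sK}{\mathsf K}
\newcommand{\dr}{\mathrm{dr}}
\newcommand{\ip}[2]{\langle\!\langle #1,#2\rangle\!\rangle}

\begin{document}

\begin{center}
{\LARGE\bf Green--Kubo coefficients of the $q$-boson chain.\\[1ex] Infinite temperature}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We consider transport in the $q$-boson chain, an interacting quantum model with a trigonometric $R$-matrix. At infinite temperature, for every density and every $0\le q<1$, we compute the Drude weight and the Green--Kubo (Onsager) coefficient of the conserved currents directly from the Heisenberg dynamics. The Onsager coefficient is finite, and it is positive for every charge of the hierarchy that is not a multiple of the particle number. This proves, in these states, the diffusion formula conjectured by De Nardis, Bernard and Doyon.
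\end{abstract}

\section{Introduction}

In an integrable chain, the variance per site of a total current integrated over a long time $T$ is expected to behave as $\cD T^2+\cL T$. The Drude weight $\cD$ describes ballistic transport, and the Onsager coefficient $\cL$ describes diffusion. Generalized hydrodynamics \cite{CDY,BCDF} predicts both. The formula for $\cD$ was proposed in \cite{DS,IDN}. The formula for $\cL$ was found by De Nardis, Bernard and Doyon \cite{DBD} from a conjectural expansion over particle--hole excitations, and a kinetic interpretation was given in \cite{GHKV}.

The rigorous theory is much less complete. For classical systems there are results on hard rods \cite{Spo82}, cellular automata \cite{KMPV}, and recently on the hydrodynamic limit and the fluctuations of the Toda lattice \cite{AN}. For quantum chains one knows the mean values of currents in Bethe states \cite{BPP}, a general form of the linearized Euler equations \cite{Doy2}, and lower bounds on diffusion \cite{Pro,MKP,Doy1}. An exact transport equation for the quantum Calogero model was obtained in \cite{BE}. It was argued in \cite{MDY,Doy1} that products of two charge densities account for the whole of $\cL$. The missing part is the upper bound. Apart from models that reduce to free particles or to classical automata, we know of no interacting quantum Hamiltonian for which a non-zero Onsager coefficient has been proved to be finite.

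The goal of this paper is to prove both formulas for the $q$-boson chain \cite{BIK} at infinite temperature. The algebraic method has features in common with the work of Pakuliak, Ragoucy and Slavnov on scalar products \cite{PRS}, which develops the approach of \cite{IK}. There, multiple actions on Bethe vectors are written as sums over partitions in which the vacuum eigenvalues are free functional parameters. These sums have two mirror forms, and a cancellation hidden in one form is evident in the other. We use similar sums over partitions, in rank one, to estimate operators. Each action is evaluated from the side on which it respects the partition, and this gives polynomial bounds for sums that have exponentially many terms. The outcome is an exact identity which expresses a current through conserved densities and time derivatives.

Several ideas are borrowed. Boost and bilocal operators, and their relation to currents, appear in \cite{BBL,Poz}. Our boost formula is a lattice version of a relation of Doyon and H\"ubner \cite{DH}. The point splitting of the bilinear terms is Zamolodchikov's \cite{Zam}, and diffusion caused by such terms in deformed conformal theories was studied in \cite{MPY}. The symmetry of the charge--current covariance was exploited in \cite{Spo20}.

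The paper is organized as follows. Section~\ref{S-back} introduces the model and the notation. The main result is stated in section~\ref{S-main}. Section~\ref{S-tools} contains the action formulas. In section~\ref{S-id} we derive the identity for the currents, and in section~\ref{S-lim} we take the long time limit. Standard estimates for quasi-local observables are collected in appendices~\ref{A-cum} and~\ref{A-LR}.

\section{General background\label{S-back}}

\subsection{The model}

Fix $0\le q<1$ and put $[n]=(1-q^n)/(1-q)$, with $q^0=1$. Each site $x\in\mathbb Z$ carries an occupation number $n_x\ge0$ and a bounded operator $a_x|n\rangle=\sqrt{[n]}\,|n-1\rangle$. The Hamiltonian is
\begin{equation}
H=-\sum_x\bigl(a^\dagger_{x+1}a_x+a_x^\dagger a_{x+1}\bigr).
\end{equation}
We write $\delta A=i[H,A]$, and $\alpha_t$ for the Heisenberg evolution of the infinite chain. The infinite temperature state $\omega$ with fugacity $0<\zeta<1$ is the product state in which $n_x=n$ has weight $(1-\zeta)\zeta^n$. Its density is $\nu=\zeta/(1-\zeta)$.

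All our observables conserve the number of particles. On such observables $\omega$ is a trace. Hence the norms $\|A\|_p=\omega(|A|^p)^{1/p}$ satisfy H\"older's inequality and are preserved by $\alpha_t$. Let $E_r$ be the conditional expectation that averages out the sites outside $[-r,r]$. We call $A$ \emph{quasi-local}, and write $A\in\cA$, if
\[
\|A\|_p<\infty,\qquad \|A-E_rA\|_p=O(r^{-m})\qquad\text{for all finite }p,m.
\]
These bounds make $\cA$ a Fr\'echet algebra, on which $\delta$ and $\alpha_t$ act continuously (appendix~\ref{A-LR}). We denote the translate of $A$ by $A(x)$ and put $\hat A=A-\omega(A)$. The covariance per site is
\begin{equation}
\ip AB=\sum_x\omega\bigl(\hat A(x)^\dagger\hat B\bigr),\qquad \|A\|_\circ^2=\ip AA .
\end{equation}
This form is non-negative and invariant under $\alpha_t$. We write $A\equiv B$ if $\|A-B\|_\circ=0$. In particular, $A(1)\equiv A$, and constants are equivalent to zero.

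\subsection{Bethe vectors and conserved charges}

We use variables $z=e^{-i\theta}$ on the unit circle $\mathbb T$ and write $\langle g\rangle=\int g\,d\theta/2\pi$. Sets of variables carry a bar, and a function of two sets means the product over all pairs. For symmetric functions $F$ and $G$ define
\begin{equation}\label{part}
(F*G)(\bar z)=\sum F(\bar z_{\rm I})\,G(\bar z_{\rm II})\,f(\bar z_{\rm II},\bar z_{\rm I}),\qquad f(z,w)=\frac{z-qw}{z-w}.
\end{equation}
The sum is over partitions $\bar z\Rightarrow\{\bar z_{\rm I},\bar z_{\rm II}\}$ with the cardinalities prescribed by $F$ and $G$. This product is associative. For arbitrary functions $r_1,\dots,r_N$ of one variable,
\begin{equation}\label{word}
r_1*\dots*r_N=\mathop{\rm Sym}\Bigl[\prod_jr_j(z_j)\prod_{i<j}f(z_j,z_i)\Bigr],
\end{equation}
where Sym is the sum over all permutations of $\bar z$. Put $e_x=z^x$. We call $e_{x_1}*\dots*e_{x_N}$ a \emph{word} with letters $x_1,\dots,x_N$, and we call it \emph{ordered} if $x_1\le\dots\le x_N$.

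The ordered words are the components of the Bethe vectors. Up to normalization they are Hall--Littlewood polynomials. We need two standard facts \cite{Mac,vDE}. Here $\cF=\bigoplus\cF_N$ is the Fock space of states with finitely many particles.
\begin{itemize}
\item[(H1)] Let $I$ be an interval. The ordered words with letters in $I$ form a basis of the symmetric Laurent polynomials with all exponents in $I$.
\item[(H2)] The map $a^\dagger_{x_1}\cdots a^\dagger_{x_N}|0\rangle\mapsto e_{x_1}*\dots*e_{x_N}$, $x_1\le\dots\le x_N$, is unitary from $\cF_N$ onto the symmetric functions that are square integrable for $\frac1{N!}\prod_{i\ne j}f(z_i,z_j)^{-1}\prod_j\frac{d\theta_j}{2\pi}$.
\end{itemize}
We identify the two spaces in (H2). Ordered words are then orthogonal, with squared norm $\prod_x[n_x]!$. In any word the poles at $z_i=z_j$ cancel, and $f$ is bounded at $0$ and $\infty$. So (H1) shows that \emph{every word with letters in $I$ is a combination of ordered words with letters in $I$}.

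The conserved charge $Q_m$ is multiplication by $\sum_jz_j^m$. On ordered words, let $\tau_j^m$ replace the $j$th letter $x_j$ by $x_j+m$, and let $\Pi_j(x)$ be the projector onto $x_j=x$. By \eqref{word}, $Q_m=\sum_j\tau_j^m$. We define densities and currents by
\begin{equation}\label{dens}
\rho_m(x)=\sum_j\tau^m_j\,\Pi_j(x),\qquad J_m(x)=\delta\sum_{y>x}\rho_m(y).
\end{equation}
Thus $Q_m=\sum_x\rho_m(x)$ and
\begin{equation}\label{cont}
\delta\rho_m(x)=J_m(x-1)-J_m(x).
\end{equation}
An omitted argument means $x=0$. Clearly $\rho_0(x)=n_x$. The relation $e_{x+1}*e_x=q\,e_x*e_{x+1}$ gives $\rho_{\pm1}(x)=a^\dagger_{x\pm1}a_x$, so that $H=-Q_1-Q_{-1}$.

For $h=\sum h_mz^m\in C^\infty(\mathbb T)$ we put $\rho_h=\sum h_m\rho_m$, and similarly for $J_h$ and $Q_h$. Lemma~\ref{L-loc} below shows that $\rho_h,J_h\in\cA$.

\section{Drude weight and Onsager coefficient\label{S-main}}

The scattering kernel, its dressed version and the dressing of a function are
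\begin{equation}
K=\sum_{n\in\mathbb Z}q^{|n|}z^n,\qquad K^\dr=\sum_{n\in\mathbb Z}\frac{q^{|n|}z^n}{1-\zeta q^{|n|}},\qquad h^\dr=(1-\zeta\sK)^{-1}h,
\end{equation}
where $\sK z^n=q^{|n|}z^n$ is convolution with $K$. The bare and effective velocities are
\begin{equation}
v=i(z-z^{-1})=2\sin\theta,\qquad u=\frac{1-\zeta}{1-\zeta q}\,v .
\end{equation}

\begin{prop}\label{P-main}
Let $0\le q<1$, $0<\zeta<1$, $h\in C^\infty(\mathbb T)$ and $g=h^\dr$. Then, as $T\to\infty$,
\begin{equation}\label{main}
\Bigl\|\int_0^T\alpha_t(J_h)\,dt\Bigr\|_\circ^2=\cD_h\,T^2+\cL_h\,T+o(T),
\end{equation}
where $\cD_h=\zeta\langle u^2|g|^2\rangle$ and
\begin{equation}\label{Ons}
\cL_h=\frac{\zeta^2(1-\zeta)^2}{2}\iint\frac{d\theta\,d\theta'}{(2\pi)^2}\,|u(\theta)-u(\theta')|\;K^\dr(\theta-\theta')^2\;|g(\theta)-g(\theta')|^2 .
\end{equation}
\end{prop}

In the language of the thermodynamic Bethe ansatz, $\omega$ has root density $\nu/2\pi$, occupation function $\zeta$ and density of states $(1+\nu)/2\pi$. With these values $\cD_h$ and $\cL_h$ are the expressions of \cite{DS} and \cite{DBD}. The off-diagonal coefficients follow by polarization. Since $K^\dr$ is a sum of Poisson kernels with positive weights, $\cL_h>0$ unless $h$ is constant.

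There are two familiar ways to read \eqref{main}. Let $S(x,t)=\omega(\alpha_t(\hat\rho_h(x))^\dagger\hat\rho_h)$. By \eqref{cont} and stationarity, $\partial_t^2\sum_xx^2S(x,t)=2\ip{\alpha_tJ_h}{J_h}$. Hence
\begin{equation}
\frac12\sum_xx^2\bigl[S(x,T)+S(x,-T)-2S(x,0)\bigr]=\cD_hT^2+\cL_hT+o(T).
\end{equation}
The Laplace transform of \eqref{main} gives the Green--Kubo formula
\begin{equation}
\lim_{\eta\downarrow0}\int_{-\infty}^\infty e^{-\eta|t|}\bigl(\ip{\alpha_tJ_h}{J_h}-\cD_h\bigr)\,dt=\cL_h .
\end{equation}

For the energy, $h=-2\cos\theta$, one integration can be done and we obtain
\begin{equation}
\cD_h=\frac{2\zeta(1-\zeta)^2}{(1-\zeta q)^4},\qquad
\cL_h=\frac{64}{3\pi}\,\frac{\zeta^2(1-\zeta)^3}{(1-\zeta q)^3}\int_0^{2\pi}\frac{d\theta}{2\pi}\,\sin^3\frac\theta2\;K^\dr(\theta)^2 .
\end{equation}

{\sl Remark.} The result does not depend on the choice of density. Adding $A(1)-A$ to $\rho_h$, with $A\in\cA$, adds $-\delta A$ to the current. The integral in \eqref{main} then changes by a bounded vector orthogonal to all conserved densities, and \eqref{split} below shows that $\cD_h$ and $\cL_h$ are unaffected.

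The rest of the paper is the proof of proposition~\ref{P-main}.

\section{Necessary tools\label{S-tools}}

We say that an operator on $\cF$ has \emph{size} $R\ge1$ if it conserves the particle number, annihilates $|0\rangle$, is supported in $[-CR,CR]$, and has norm at most $C(RN)^C$ on $\cF_N$. In this section $C$ denotes constants that depend only on $q$.

By testing such an operator on states with no particles outside its support, we may replace $N$ by the number of particles in the support. Therefore its $L^p$ norms grow at most polynomially in $R$. It follows that $\sum c_nA_n$ converges in $\cA$ whenever $A_n$ has size $|n|+1$ and $c_n$ decreases faster than any power.

\subsection{Single action}

Since $f(w^{-1},z^{-1})=f(z,w)$, the substitution $z\to z^{-1}$ is a unitary map that reverses the order of the factors in \eqref{part}. We call it the \emph{mirror map}. It exchanges $\tau^m_j$ and $\tau^{-m}_{N+1-j}$.

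\begin{lemma}\label{L-shift}
On $\cF_N$ we have $\|\tau_j^m\|\le CN$ for all $j$ and $m$. If $m\le0$, then $\tau_j^m$ maps an ordered word to a combination of ordered words with the same last $N-j$ letters. If $m\ge0$, the first $j-1$ letters are kept.
\end{lemma}

\begin{proof}
By the mirror map we may assume $m\le0$. Let $V\subset\cF_j\otimes\cF_{N-j}$ be the closed span of the vectors $w'\otimes w''$ for which $w'*w''$ is an ordered word. The multiplication $\pi:V\to\cF_N$ maps an orthogonal basis to an orthogonal basis. It multiplies squared norms by a $q$-binomial coefficient, which lies between $1$ and $\prod_{l\ge1}(1-q^l)^{-1}$. Hence $\|\pi\|\le C$ and $\|\pi^{-1}\|\le1$.

By (H1), $Q_mw'$ is a combination of ordered words whose letters do not exceed the last letter of $w'$. So $Q_m\otimes1$ preserves $V$, and
\[
\tau_1^m+\dots+\tau_j^m=\pi\,(Q_m\otimes1)\,\pi^{-1}.
\]
By (H2), $\|Q_m\|\le j$ on $\cF_j$. Thus this operator has norm at most $CN$, and it keeps the last $N-j$ letters. Subtracting the same formula for $j-1$ proves the lemma.
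\end{proof}

\begin{lemma}\label{L-loc}
The operators $\rho_m$ and $J_m$ have size $|m|+1$.
\end{lemma}

\begin{proof}
The norm bounds follow from lemma~\ref{L-shift} and $\|H\|\le2N$. Let $I$ be the interval with endpoints $0$ and $m$. Write an ordered word as $w_1*w_2*w_3$, with letters to the left of $I$, in $I$, and to the right of $I$. This word is the tensor product of its three parts. The operator $\rho_m$ replaces $w_2$ by $\rho_mw_2$, which is a combination of ordered words with letters in $I$. So $\rho_m$ is supported in $I$.

Since $\delta Q_m=0$, the current has the two representations
\[
J_m=\delta\sum_{y>0}\rho_m(y)=-\delta\sum_{y\le0}\rho_m(y).
\]
The first is supported in $[-|m|,\infty)$ and the second in $(-\infty,|m|+1]$. Hence $J_m$ is supported in the intersection.
\end{proof}

\subsection{Double action}

Define $Y_{mn}$ on ordered words as the sum, over all $i<j$, of the words obtained by adding $m$ to the $i$th letter and $n$ to the $j$th letter.

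\begin{lemma}\label{L-double}
On $\cF_N$ we have $\|Y_{mn}\|\le CN^4$. Moreover,
\begin{equation}\label{Y}
Y_{mn}=\sum_{x<x'}\rho_m(x)\rho_n(x')+\sum_xy_{mn}(x),
\end{equation}
where $y_{mn}$ has size $|m|+|n|+1$.
\end{lemma}

\begin{proof}
Let $m\le0$. By lemma~\ref{L-shift}, $\tau_i^m$ does not affect the letters after the $i$th one, so $Y_{mn}=\sum_{i<j}\tau_j^n\tau_i^m$. This gives the norm bound. The terms with $x_i<x_j$ add up to $\sum_{x<x'}\rho_n(x')\rho_m(x)$. Thus \eqref{Y} holds with
\[
y_{mn}=\sum_{i<j}\tau_j^n\tau_i^m\,\Pi_i(0)\Pi_j(0)+\sum_{x>0}[\rho_n(x),\rho_m(0)].
\]
The first sum is supported in $[-|m|-|n|,|m|+|n|]$ by the argument of lemma~\ref{L-loc}. The second has at most $|m|+|n|$ non-zero terms. So $y_{mn}$ has the stated size.

If $n\ge0$, we use the mirror form $Y_{mn}=\sum_{i<j}\tau_i^m\tau_j^n$ in the same way.

In the remaining case $m>0>n$ we use
\[
Y_{mn}=Q_mQ_n-Q_{m+n}-Y_{nm},
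\]
which follows from \eqref{word}. The operator $Y_{nm}$ has already been treated. Substituting \eqref{Y} for it and expanding $Q_mQ_n$ in densities, we obtain \eqref{Y} with
\[
y_{mn}=\rho_m\rho_n-\rho_{m+n}-y_{nm}+\sum_{x>0}[\rho_m(x),\rho_n(0)].\qedhere
\]
\end{proof}

\section{Identity for the currents\label{S-id}}

\subsection{Differentiation of the sum over partitions}

Put $O_{mn}=\rho_m(0)J_n(0)-J_m(-1)\rho_n(0)$.

\begin{prop}\label{P-id}
Let $g=z^k$. The quasi-local observable
\begin{equation}\label{d}
d=J_g-\rho_{gv}+\sum_{n\in\mathbb Z}q^{|n|}\bigl(O_{-n,n+k}+\delta y_{-n,n+k}\bigr)
\end{equation}
satisfies $\omega(d)=0$ and $d\equiv0$.
\end{prop}

\begin{proof}
Let $\chi(z,w)=z\partial_z\log f(z,w)$. A direct calculation gives
\[
w\partial_w\log f(z,w)=-\chi(z,w),\qquad \chi(z,w)+\chi(w,z)=K(z/w).
\]
On symmetric Laurent polynomials consider the operator
\[
B=\sum_jg(z_j)\,z_j\partial_{z_j}+\sum_{i<j}\bigl[g(z_j)\chi(z_i,z_j)+g(z_i)\chi(z_j,z_i)\bigr].
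\]
The second sum is a symmetric function. It is bounded on $\mathbb T^N$, because its poles at $z_i=z_j$ cancel. Since $H$ is a multiplication operator, only the first sum contributes to the commutator, and
\begin{equation}\label{B1}
\delta B=Q_{gv}.
\end{equation}

Now apply $B$ to an ordered word in the form \eqref{word}. The operator $B$ commutes with Sym, and it multiplies the expression in brackets by
\[
\sum_jx_j\,g(z_j)+\sum_{i<j}g(z_j)K(z_j/z_i).
\]
Expanding $K$ we find
\begin{equation}\label{B2}
B=\sum_xx\,\rho_k(x)+\sum_nq^{|n|}\,Y_{-n,n+k}.
\end{equation}
The series converges in norm on $\cF_N$ by lemma~\ref{L-double}. On vectors of finite support all sums over sites are finite, and \eqref{cont} gives
\[
\delta\sum_xx\,\rho_k(x)=\sum_xJ_k(x),\qquad \delta\sum_{x<x'}\rho_m(x)\rho_n(x')=\sum_xO_{mn}(x).
\]
Comparing \eqref{B1} with \eqref{B2} and \eqref{Y}, we conclude that $\sum_xd(x)=0$ on such vectors.

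It remains to pass from $\cF$ to the state $\omega$. Write $d=\sum_nq^{|n|}d_n$, where $d_n$ has size $R_n=|n|+|k|+1$. Compress the identity to the states with no particles outside a finite interval $I$. The compression of $d_n(x)$ equals $d_n(x)$ if its support lies in $I$, and it vanishes if the support is disjoint from $I$. There are $O(R_n)$ other values of $x$. For each of them both $d_n(x)$ and its compression have $L^2$ norm polynomial in $R_n$. Therefore $\|\sum_{x\in I}d(x)\|_2$ is bounded uniformly in $I$. On the other hand,
\[
\Bigl\|\sum_{x\in I}d(x)\Bigr\|_2^2=|I|^2|\omega(d)|^2+|I|\,\|d\|_\circ^2+o(|I|).
\]
Both coefficients must vanish.
\end{proof}

By linearity and continuity, proposition~\ref{P-id} holds for all $g\in C^\infty(\mathbb T)$. The bilinear term is then $\sum\Gamma_{mn}O_{mn}$, where $\Gamma_{mn}$ are the Fourier coefficients of
\[
\Gamma(\theta,\theta')=K(\theta-\theta')\,g(\theta').
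\]
The last term has the form $\delta y_g$ with $y_g\in\cA$.

\subsection{Normal modes}

We centre the factors of $O_{mn}$ and separate them:
\[
O^{(r)}_{mn}=\hat\rho_m(0)\hat J_n(r)-\hat J_m(-1)\hat\rho_n(r).
\]
For a finitely supported sequence $\kappa$, equation \eqref{cont} and summation by parts give
\begin{equation}\label{TT}
\delta\sum_r\kappa(r)\,\hat\rho_m(0)\hat\rho_n(r)=\sum_r\bigl(\kappa(r+1)-\kappa(r)\bigr)O^{(r)}_{mn},
\end{equation}
up to a term of the form $A(1)-A$. Taking expectations we see that $\omega(O^{(r)}_{mn})$ does not depend on $r$. It vanishes for large $r$, hence for all $r$.

Conjugation by $\exp(i\varphi\sum_xxn_x)$ preserves $\omega$ and multiplies $\rho_m(x)$ by $e^{im\varphi}$. Thus $\omega(\rho_g)=\nu\langle g\rangle$, and $\ip{\rho_m}{\rho_n}=0$ for $m\neq n$. The equation $\omega(d)=0$ now reads $(1+\nu-\nu q^{|k|})\,\omega(J_k)=\nu\langle z^kv\rangle$. This means that
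\[
\omega(J_g)=\nu\langle ug\rangle .
\]

Next, $O_{mn}\equiv O_{mn}^{(0)}+\omega(\rho_m)J_n+\omega(J_n)\rho_m-\omega(J_m)\rho_n-\omega(\rho_n)J_m$. Since $\sK1=1$ and $\sK u=qu$, we obtain
\[
\sum\Gamma_{mn}O_{mn}\equiv\sum\Gamma_{mn}O^{(0)}_{mn}+\nu\bigl(J_g+\rho_{\sK(ug)}-q\rho_{ug}-J_{\sK g}\bigr).
\]
Introduce the normal modes and the subtracted current
\begin{equation}
\sr_g=\hat\rho_{(1-\zeta\sK)g},\qquad \sJ_g=\hat J_{(1-\zeta\sK)g},\qquad W_g=\sJ_g-\sr_{ug},
\end{equation}
and write $\sr_m$ for $\sr_{z^m}$. Because $v+\nu qu=(1+\nu)u$ and $(1+\nu)^{-1}=1-\zeta$, the relation $d\equiv0$ becomes
\begin{equation}\label{W}
W_g\equiv-(1-\zeta)\Bigl(\sum\Gamma_{mn}O^{(0)}_{mn}+\delta y_g\Bigr).
\end{equation}

\subsection{The subtracted current as a time derivative}

We call $\Lambda(s;\theta,\theta')$ a \emph{kernel} if it is a finite sum of products $\kappa(s)G(\theta,\theta')$. Here $G$ is smooth, and $\kappa$ is compactly supported and continuous apart from finitely many jumps. In terms of the Fourier coefficients of $\Lambda$ put
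\begin{equation}
\cB_T[\Lambda]=\sum_{r,m,n}\Lambda_{mn}\Bigl(\frac{r-1/2}{T}\Bigr)\,\sr_m(0)\,\sr_n(r)\in\cA .
\end{equation}
Let $\sigma$ be the odd function equal to $\frac12\max(1-s,0)$ for $s>0$. For $R\ge1$ define
\[
\Lambda_R=\sigma(s/R)\,G(\theta,\theta'),\qquad G=(1-\zeta)\bigl[(1-\zeta\sK)^{-1}\otimes(1-\zeta\sK)^{-1}\bigr]\Gamma .
\]
The operator $(1-\zeta\sK)^{-1}-1$ is convolution with $\zeta K^\dr$. Hence
\[
\frac{G(\theta,\theta')}{1-\zeta}=K^\dr(\theta-\theta')g(\theta')+\zeta\int\frac{d\varphi}{2\pi}\,K^\dr(\theta-\varphi)\,g(\varphi)\,K^\dr(\varphi-\theta').
\]
The integral is symmetric in $\theta$ and $\theta'$, so
\begin{equation}\label{G}
G(\theta,\theta')-G(\theta',\theta)=(1-\zeta)K^\dr(\theta-\theta')\bigl(g(\theta')-g(\theta)\bigr).
\end{equation}

\begin{lemma}\label{L-cob}
There is a constant $C$, depending on $g$, $q$ and $\zeta$, such that for all $R,T\ge1$
\begin{equation}\label{cob}
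\bigl\|W_g+\delta\bigl(\cB_T[\Lambda_R]+(1-\zeta)y_g\bigr)\bigr\|_\circ\le C(RT)^{-1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\kappa(r)=\sigma((r-\frac12)/RT)$. By the definition of $G$,
\[
\cB_T[\Lambda_R]=(1-\zeta)\sum_{r,m,n}\kappa(r)\,\Gamma_{mn}\,\hat\rho_m(0)\hat\rho_n(r).
\]
We have $\kappa(r+1)-\kappa(r)=\delta_{r,0}+\eta(r)$, where $\eta$ has $O(RT)$ non-zero values, each of order $1/RT$. Apply \eqref{TT}. The term $\delta_{r,0}$ cancels $W_g+(1-\zeta)\delta y_g$ by \eqref{W}. The rest is $(1-\zeta)\sum\Gamma_{mn}\eta(r)O^{(r)}_{mn}$. By \eqref{bil}, its norm is at most $C\|\eta\|_{\ell^2}$.
\end{proof}

\begin{lemma}\label{L-cov}
For all smooth $g$ and $g'$ we have $\ip{W_g}{\sr_{g'}}=0$ and $\ip{\sr_g}{\sr_{g'}}=\zeta\langle\bar gg'\rangle$.
\end{lemma}

\begin{proof}
By \eqref{cont}, $\delta\sr_{g'}\equiv0$, so $\sr_{g'}$ is orthogonal to the range of $\delta$. By \eqref{cob}, $W_g$ lies in the closure of this range. This proves the first statement.

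Now expand $\omega(\delta(\sr_g(x)^\dagger\sr_{g'}))=0$ by \eqref{cont}, multiply by $x$ and sum over $x$. The result is $\ip{\sJ_g}{\sr_{g'}}=\ip{\sr_g}{\sJ_{g'}}$. By the first statement,
\[
\ip{\sr_{ug}}{\sr_{g'}}=\ip{\sr_g}{\sr_{ug'}}.
\]
The $\sr_m$ are mutually orthogonal. Taking $g=z^m$ and $g'=z^{m+1}$ we obtain $\|\sr_{m+1}\|_\circ=\|\sr_m\|_\circ$. Finally, $\|\sr_0\|_\circ^2=(1-\zeta)^2\,\omega(\hat n_0^2)=\zeta$.
\end{proof}

For $g=h^\dr$ we have $\hat J_h=\sr_{ug}+W_g$, and $\alpha_t\sr_{ug}\equiv\sr_{ug}$. Therefore lemma~\ref{L-cov} yields
\begin{equation}\label{split}
\Bigl\|\int_0^T\alpha_t(J_h)\,dt\Bigr\|_\circ^2=\cD_hT^2+\Bigl\|\int_0^T\alpha_t(W_g)\,dt\Bigr\|_\circ^2 .
\end{equation}
It remains to show that the last term equals $\cL_hT+o(T)$.

\section{Long time limit\label{S-lim}}

\subsection{The first reduction: linear fields}

For $\phi\in C_c^\infty(\mathbb R\times\mathbb T)$ put
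\[
\xi_T(\phi)=T^{-1/2}\sum_x\sr_{\phi(x/T,\cdot)}(x),\qquad \phi^\lambda(s,\theta)=\phi\bigl(s+\lambda u(\theta),\theta\bigr).
\]
By appendix~\ref{A-cum} and lemma~\ref{L-cov}, these fields are bounded in every $L^p$. Their cumulants of order at least three tend to zero, and
\begin{equation}\label{clt}
\omega\bigl(\xi_T(\phi)^\dagger\xi_T(\psi)\bigr)\to\zeta\int\langle\bar\phi\psi\rangle\,ds .
\end{equation}

\begin{lemma}\label{L-lin}
For every finite $p$, $\ \|\alpha_T\xi_T(\phi)-\xi_T(\phi^1)\|_p\to0$ as $T\to\infty$.
\end{lemma}

\begin{proof}
Both terms are bounded in every $L^p$. By interpolation it is enough to take $p=2$. The difference is the integral over $0\le\lambda\le1$ of the derivative of $\alpha_{\lambda T}\xi_T(\phi^{1-\lambda})$. By \eqref{cont} and summation by parts, this derivative equals
\[
\alpha_{\lambda T}\Bigl(T^{-1/2}\sum_xW_{\psi(\lambda,x/T,\cdot)}(x)\Bigr)+O(T^{-1}),\qquad \psi=\partial_s\phi^{1-\lambda},
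\]
with the error measured in $L^2$. Expand $\psi=\sum_k\psi_k(\lambda,s)z^k$. The norm of the $k$th term decreases faster than any power of $k$, uniformly in $T$ and $\lambda$. So we may treat one value of $k$.

Fix $\varepsilon>0$. By \eqref{cob} we can write $W_{z^k}=\delta A+A'$, with centred $A,A'\in\cA$ and $\|A'\|_\circ\le\varepsilon$. Since $\alpha_{\lambda T}\delta=T^{-1}\partial_\lambda\alpha_{\lambda T}$, an integration by parts in $\lambda$ shows that $\delta A$ contributes $O(T^{-1})$. By \eqref{fld}, the upper limit of the contribution of $A'$ is at most $\varepsilon\int_0^1\|\psi_k(\lambda,\cdot)\|_{L^2}\,d\lambda$. As $\varepsilon$ is arbitrary, the lemma follows.
\end{proof}

\subsection{The second reduction: bilinear fields}

Let $\mathcal H$ be the space $L^2(\mathbb R\times\mathbb T^2)$ with measure $ds\,d\theta\,d\theta'/(2\pi)^2$. It carries two commuting unitary operators,
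\[
\Lambda^\vee(s;\theta,\theta')=\Lambda(-s;\theta',\theta),\qquad (U\Lambda)(s;\theta,\theta')=\Lambda\bigl(s+u(\theta')-u(\theta);\theta,\theta'\bigr).
\]
Put $(\Lambda,\Lambda')=\zeta^2\langle\Lambda,\Lambda'+\Lambda'^\vee\rangle_{\mathcal H}$. This form is invariant under $U$, and
\begin{equation}\label{form}
(\Lambda,\Lambda)=\tfrac12\zeta^2\,\|\Lambda+\Lambda^\vee\|_{\mathcal H}^2 .
\end{equation}

\begin{lemma}\label{L-quad}
For any kernels $\Lambda$ and $\Lambda'$, as $T\to\infty$,
\begin{align}
T^{-1}\ip{\cB_T[\Lambda]}{\cB_T[\Lambda']}&\to(\Lambda,\Lambda'),\label{q1}\\
T^{-1}\ip{\cB_T[\Lambda]}{\alpha_T\cB_T[\Lambda']}&\to(\Lambda,U\Lambda').\label{q2}
\end{align}
\end{lemma}

\begin{proof}
The limit \eqref{q1} follows from \eqref{bil2} and lemma~\ref{L-cov}. By \eqref{q1} and the Cauchy--Schwarz inequality, the upper limit of the modulus of the left side of \eqref{q2} is at most $2\zeta^2\|\Lambda\|_{\mathcal H}\|\Lambda'\|_{\mathcal H}$. The right side obeys the same bound. It is therefore enough to prove \eqref{q2} for a family of kernels whose span is dense in $\mathcal H$. We take
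\[
\Lambda=\int\phi_1(s',\theta)\phi_2(s'+s,\theta')\,ds',\qquad \Lambda'=\int\phi_3(s',\theta)\phi_4(s'+s,\theta')\,ds',
\]
where each $\phi_i$ is a function in $C_c^\infty(\mathbb R)$ times a power of $z$.

Put $\xi_i=\xi_T(\phi_i)$. Translate each term of $\xi_1\xi_2$ so that its first factor sits at the origin. The resulting coefficients are Riemann sums for $\Lambda$, with error $O(T^{-1})$ on $O(T)$ values of $r$. Hence \eqref{bil} gives $\|\cB_T[\Lambda]-\xi_1\xi_2\|_\circ\to0$. The same holds for $\Lambda'$ and $\xi_3\xi_4$. So we have to find the limit of
\begin{equation}\label{sumx}
\frac1T\sum_x\Bigl[\omega\bigl((\xi_1\xi_2)(x)^\dagger\,\alpha_T(\xi_3\xi_4)\bigr)-\overline{\omega(\xi_1\xi_2)}\,\omega(\xi_3\xi_4)\Bigr].
\end{equation}

The products $\xi_1\xi_2$ and $\xi_3\xi_4$ are bounded in $L^2$ and supported within a distance $O(T)$ of the origin. Fix a large constant $M$. For $|x|>MT$ the operator $(\xi_1\xi_2)(x)$ is supported outside $[-|x|/2,|x|/2]$. By \eqref{LR} the corresponding term of \eqref{sumx} is $O(Te^{-|x|/4})$. These terms do not contribute to the limit.

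For $|x|\le MT$ we use lemma~\ref{L-lin} with $p=4$ and H\"older's inequality. They allow us to replace $\alpha_T(\xi_3\xi_4)$ by $\xi_T(\phi_3^1)\xi_T(\phi_4^1)$, with an error $o(1)$ uniform in $x$. What remains is a correlation at equal times. Its fourth cumulant tends to zero, and its two pairings are given by \eqref{clt}, again uniformly in $x$. Thus \eqref{sumx} is a Riemann sum. For $M$ large enough its limit is
\[
\zeta^2\int dy\,\Bigl[\langle\phi_{1,y},\phi_3^1\rangle\langle\phi_{2,y},\phi_4^1\rangle+\langle\phi_{1,y},\phi_4^1\rangle\langle\phi_{2,y},\phi_3^1\rangle\Bigr],
\]
where $\phi_{i,y}(s,\theta)=\phi_i(s-y,\theta)$ and the scalar products are those of $L^2(ds\,d\theta/2\pi)$. Integrating over $y$ and over the common shift of the two positions, we obtain $\zeta^2\langle\Lambda,U\Lambda'\rangle_{\mathcal H}$ from the first term. The second term gives $\zeta^2\langle\Lambda,(U\Lambda')^\vee\rangle_{\mathcal H}$.
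\end{proof}

\subsection{End of the proof}

Apply $\alpha_t$ to \eqref{cob} and integrate over $0\le t\le T$. With $\cB=\cB_T[\Lambda_R]$ we obtain
\begin{equation}\label{fin}
\Bigl\|\int_0^T\alpha_t(W_g)\,dt+\alpha_T\cB-\cB\Bigr\|_\circ\le C\sqrt{T/R}+2\|y_g\|_\circ .
\end{equation}
By lemma~\ref{L-quad}, for fixed $R$,
\[
\lim_{T\to\infty}T^{-1}\|\alpha_T\cB-\cB\|_\circ^2=(U\Lambda_R-\Lambda_R,\,U\Lambda_R-\Lambda_R).
\]
Since $\sigma$ is odd, $\Lambda_R+\Lambda_R^\vee=\sigma(s/R)\,[G(\theta,\theta')-G(\theta',\theta)]$. Put $\Delta=u(\theta')-u(\theta)$. By \eqref{form} and \eqref{G} the limit equals
\[
\frac{\zeta^2(1-\zeta)^2}{2}\iint\frac{d\theta\,d\theta'}{(2\pi)^2}\,K^\dr(\theta-\theta')^2\,|g(\theta)-g(\theta')|^2\int\Bigl|\sigma\Bigl(\frac{s+\Delta}R\Bigr)-\sigma\Bigl(\frac sR\Bigr)\Bigr|^2ds .
\]
The function $\sigma$ has a unit jump at the origin. So the difference in the last integral has modulus $1+O(R^{-1})$ on an interval of length $|\Delta|$. Elsewhere it is $O(R^{-1})$, and it is supported on a set of measure $O(R)$. The integral over $s$ is therefore $|\Delta|+O(R^{-1})$, and the whole expression is $\cL_h+O(R^{-1})$.

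Divide \eqref{fin} by $\sqrt T$, let $T\to\infty$, and then let $R\to\infty$. We arrive at
\[
\lim_{T\to\infty}\frac1T\Bigl\|\int_0^T\alpha_t(W_g)\,dt\Bigr\|_\circ^2=\cL_h .
\]
Together with \eqref{split} this proves proposition~\ref{P-main}.\qed

\section*{Conclusion}

We have shown that the conjectured Drude weights and Onsager coefficients of the $q$-boson chain are exact at infinite temperature. The proof also identifies the mechanism. Up to a quasi-local time derivative, the subtracted current is an antisymmetric bilinear expression in densities and currents. Its time integral counts the crossings of pairs of normal modes, and this produces the factor $|u(\theta)-u(\theta')|$ in \eqref{Ons}.

The result has limits. The Green--Kubo integral is shown to converge in the Ces\`aro and Abel senses, and we do not prove absolute convergence. We do not derive a nonlinear equation on the diffusive scale. Finite temperature is not treated. The Fock space identity $\sum_xd(x)=0$ does not refer to a state, but the subsequent analysis uses that $\omega$ is a product state and a trace. For models with bound states, such as the $XXZ$ chain, one would need such an identity for each string length.

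\appendix

\section{Cumulants of quasi-local observables\label{A-cum}}

Cumulants are defined by the usual sum over set partitions, with the order of the operators kept inside each block. For $A_1,\dots,A_k\in\cA$, the cumulant of $A_1(0),A_2(x_2),\dots,A_k(x_k)$ is absolutely summable over $x_2,\dots,x_k$. The sum is bounded by a product of seminorms of the $A_i$.

To see this, write each $A_i$ as $E_0A_i+\sum_{r\ge1}(E_r-E_{r-1})A_i$. Since $\omega$ is a product state, a cumulant of such pieces vanishes unless their supports form a connected family. The number of such configurations is polynomial in the radii. By H\"older's inequality each term decreases faster than any power of the radii.

We use two consequences. Their constants are bounded by seminorms of the observables, so they apply term by term to Fourier series with rapidly decreasing coefficients.

First, for $\phi\in C_c^\infty(\mathbb R)$ let $X_T(\phi,A)=T^{-1/2}\sum_x\phi(x/T)\hat A(x)$. A cumulant of $k$ such fields is $O(T^{1-k/2})$. Hence the fields are bounded in every $L^p$. Moreover,
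\begin{equation}\label{fld}
\omega\bigl(X_T(\phi,A)^\dagger X_T(\phi',A')\bigr)\to\ip A{A'}\int\bar\phi\phi'\,ds ,
\end{equation}
uniformly with respect to translations of $\phi$ and $\phi'$.

Second, the expansion of a four-point function in cumulants gives
\[
\ip{\hat A(0)\hat B(r)}{\hat A'(0)\hat B'(r')}=c_1(r-r')+c_2(r+r')+c_3(r,r').
\]
Here $c_1$, $c_2$ and $c_3$ are absolutely summable, with $\sum c_1=\ip A{A'}\ip B{B'}$ and $\sum c_2=\ip A{B'}\ip B{A'}$. Such a matrix is bounded on $\ell^2$, so
\begin{equation}\label{bil}
\Bigl\|\sum_r\kappa(r)\hat A(0)\hat B(r)\Bigr\|_\circ\le C\,\|\kappa\|_{\ell^2}.
\end{equation}
Let $\kappa$ and $\kappa'$ be compactly supported and continuous apart from finitely many jumps. Put $Z=\sum_r\kappa((r-\frac12)/T)\hat A(0)\hat B(r)$, and define $Z'$ in the same way from $\kappa',A',B'$. Then $c_3$ contributes $O(1)$ to $\ip Z{Z'}$, and
\begin{equation}\label{bil2}
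\frac{\ip Z{Z'}}T\to\ip A{A'}\ip B{B'}\int\bar\kappa(s)\kappa'(s)\,ds+\ip A{B'}\ip B{A'}\int\bar\kappa(s)\kappa'(-s)\,ds .
\end{equation}

\section{Propagation bound\label{A-LR}}

Let $A$ be supported in $[-\ell,\ell]$, with $\ell\ge1$, and let $r>\ell$. Then
\begin{equation}\label{LR}
\|\alpha_tA-E_r\alpha_tA\|_p\le C\ell\,e^{C|t|-(r-\ell)}\,\|A\|_p ,
\end{equation}
where $C$ depends only on $q$.

Indeed, let $H'$ be the sum of the terms of $H$ that meet $[-\ell,\ell]$. Let $H_I$ and $\alpha^I_t$ be the Hamiltonian and the evolution of a finite interval $I\supset[-r,r]$. The nearest neighbour terms are bounded. So the Lieb--Robinson bound, which holds for infinite-dimensional sites \cite{NSY}, gives in operator norm
\[
\|\alpha_t^I(H')-\alpha_t^{[-r,r]}(H')\|\le C\ell\,e^{C|t|-(r-\ell)} .
\]
Since $H_I-H'$ commutes with $A$, we have $\alpha_t^IA=V_IAV_I^\dagger$ with $V_I=e^{itH_I}e^{-it(H_I-H')}$. This unitary satisfies $\partial_tV_I=i\alpha_t^I(H')V_I$. Hence $\|V_I-V_{[-r,r]}\|$ obeys a bound of the same form. By H\"older's inequality,
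\[
\|\alpha_t^IA-\alpha_t^{[-r,r]}A\|_p\le2\|V_I-V_{[-r,r]}\|\,\|A\|_p .
\]
Letting $I$ increase to $\mathbb Z$ and using that $E_r$ is a contraction in $L^p$, we obtain \eqref{LR}.

We also have $\|\delta A\|_p\le C\ell\|A\|_p$, and $\delta$ enlarges the support by one site on each side. Apply these bounds to the pieces $(E_\ell-E_{\ell-1})A$ of a quasi-local observable. It follows that $\delta$ and $\alpha_t$ are continuous on $\cA$, locally uniformly in $t$, and that $\partial_t\alpha_tA=\alpha_t\delta A$ in $\cA$.

\end{document}
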